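\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{result}{Theorem}
\numberwithin{equation}{section}

\newcommand{\ee}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
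\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}

\begin{document}
\title[Classifying tensorially absorbing inclusions]{Classifying tensorially absorbing inclusions of C*-algebras without nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all unital $\cO_2$-stable inclusions of separable C*-algebras up to isomorphism. Nothing is assumed about nuclearity, simplicity, index or conditional expectations. The invariant is weak Morita equivalence, a relation defined by completely positive approximations. The method also gives two classifications by $KK$-theory. One extends the Kirchberg--Phillips theorem to non-nuclear C*-algebras whose completely positive self-maps are approximately inner. The other shows that every unital embedding of Kirchberg algebras is asymptotically unitarily equivalent to a distinguished embedding, which is unique up to isomorphism of inclusions. Examples are given.
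\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tensorial absorption is the regularity hypothesis behind the classification of nuclear C*-algebras. Following Bisch's work on subfactors \cite{Bisch}, Sarkowicz \cite{Sarkowicz} developed it for inclusions. For a strongly self-absorbing $\cD$, an inclusion $\sA=(A_0\subseteq A_1)$ is \emph{$\cD$-stable} if it is isomorphic to
\begin{equation}
\sA\otimes\cD:=(A_0\otimes\cD\subseteq A_1\otimes\cD).
\end{equation}
He characterized this by central sequences, and proved that each unital embedding between separable $\cD$-stable algebras is approximately unitarily equivalent to a $\cD$-stable one. Approximate unitary equivalence forgets the position of the subalgebra. The finer problem, modelled on Popa's classification of amenable subfactors \cite{Popa}, is to decide when two $\cD$-stable inclusions are \emph{isomorphic}.

For $A_0=A_1$ nuclear and $\cD\in\{\cO_2,\cO_\infty\}$, this was solved by Kirchberg and Phillips \cite{Kirchberg,Phillips}; see also \cite{Gabe20,Gabe24}. For proper inclusions, the classification results known to us concern an amenable symmetry acting on a nuclear algebra. They include the theorems of Gabe and Szab\'o \cite{GabeSzabo} and Gardella \cite{Gardella} on group actions. Tools for actions of tensor categories are developed in \cite{AKK,GKN}. Outside the nuclear setting, Elliott, Li and Niu \cite{ELN} have classified certain reduced free products.

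Our first result solves the problem for $\cD=\cO_2$, for all unital separable inclusions. Two inclusions are \emph{weakly Morita equivalent} if there are correspondences in both directions whose composites have the same completely positive coefficients as the identity correspondences, up to sums and point-norm limits (Definition \ref{def:wme}).

\begin{result}[Theorem \ref{thm:O2}]\label{res:1}
Let $\sA,\sB$ be unital inclusions of separable C*-algebras. Then $\sA\otimes\cO_2\simeq\sB\otimes\cO_2$ if and only if $\sA$ and $\sB$ are weakly Morita equivalent.
\end{result}

Already for single algebras, this says exactly what $A\otimes\cO_2$ remembers about an arbitrary unital separable $A$. A unital separable simple nuclear algebra is weakly Morita equivalent to $\bC$, so Kirchberg's theorem $A\otimes\cO_2\simeq\cO_2$ is a special case.

The invariant in Theorem \ref{res:1} can be hard to compute, and we next treat two situations where $KK$-theory takes over. Call $\sA$ \emph{cp-inner} if each completely positive map $A_1\to M_n(A_1)$ sending $A_0$ into $M_n(A_0)$ is a point-norm limit of maps $a\mapsto v^*av$ with $v\in M_{1,n}(A_0)$. A single unital separable nuclear algebra is cp-inner exactly when it is a Kirchberg algebra. Call two algebras \emph{cp-equivalent} if the identity map of each factors approximately, by completely positive maps, through matrix algebras over the other. The nuclear algebras form one cp-equivalence class. The Kirchberg--Phillips theorem turns out to hold in every class.

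\begin{result}[Theorem \ref{thm:KP}]\label{res:2}
The following hold for unital separable C*-algebras.
\begin{enumerate}
\item Two cp-inner algebras are isomorphic if and only if they are cp-equivalent and there is a unit-preserving $KK$-equivalence between them.
\item Every algebra is cp-equivalent, and $KK$-equivalent in a unit-preserving way, to a cp-inner algebra, which is unique up to isomorphism.
\item In each cp-equivalence class, the cp-inner algebras satisfying the UCT are classified by $(K_0,[1],K_1)$, and all countable values occur.
\end{enumerate}
\end{result}

Finally, call a proper inclusion $\sA$ \emph{sharp} if it is cp-inner, $A_1$ is nuclear, and $A_0^{**}$ is the fixed point algebra of an automorphism of $A_1^{**}$ of order two. Both algebras are then Kirchberg algebras. The following strengthens \cite[Proposition 4.12]{Sarkowicz} in the purely infinite case, by producing a representative that is unique up to isomorphism.

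\begin{result}[Theorems \ref{thm:sharpunique} and \ref{thm:sharpexist}, Proposition \ref{prop:sharpprops}]\label{res:3}
\leavevmode
\begin{enumerate}
\item Every unital embedding between unital Kirchberg algebras is asymptotically unitarily equivalent to one whose image is a sharp inclusion.
\item Sharp inclusions $\sA,\sB$ are isomorphic if and only if there are unit-preserving $KK$-equivalences from $A_i$ to $B_i$, $i=0,1$, which intertwine the $KK$-classes of the two inclusion maps.
\item A sharp inclusion is $\cD$-stable if and only if both of its algebras are.
\end{enumerate}
\end{result}

Sharp inclusions admit no conditional expectation, so they lie outside the reach of equivariant classification.

Several ingredients are adapted from earlier work. Weak containment of correspondences comes from von Neumann algebra theory (see \cite{AD}), as does the strategy of turning completely positive factorizations into isomorphisms \cite{Haagerup}. Comparing homomorphisms through the cones of completely positive maps that they dominate is due to Kirchberg \cite{Kirchberg}; see \cite{Gabe20} for its use in uniqueness theorems. Our algebra $\cL(E)$ is a discrete version of the localization algebra of \cite{DWW}, and Lemma \ref{lem:SI} is patterned on property (SI) \cite{MatuiSato}. The main new point is the existence theorem. A weak inverse for a correspondence does the job usually done by nuclearity, and forces the correspondence to be weakly equivalent to a homomorphism.

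Section \ref{sec:prelim} collects the results we quote, and Section \ref{sec:corr} introduces correspondences of inclusions. Theorems \ref{res:1}, \ref{res:2} and \ref{res:3} are proved in Sections \ref{sec:O2}, \ref{sec:inner} and \ref{sec:sharp} respectively. Section \ref{sec:examples} contains examples and the questions that we leave open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Unless stated otherwise, an \emph{inclusion} $\sA=(A_0\subseteq A_1)$ is a unital inclusion of separable C*-algebras. A single algebra $A$ is regarded as the inclusion $A\subseteq A$. A \emph{c.p.\ map} $\sA\to\sB$ is a completely positive map $A_1\to B_1$ sending $A_0$ into $B_0$. It is a \emph{morphism} if it is a unital *-homomorphism. Approximate unitary equivalence of morphisms is always implemented by unitaries of $B_0$. Limits of maps are point-norm limits, and $a\approx_\ee b$ means $\|a-b\|<\ee$.

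The c.p.\ maps $\psi:M_n(\sA)\to\sB$ correspond to the c.p.\ maps $\psi^\flat:\sA\to M_n(\sB)$ through $\psi^\flat(a)=[\psi(e_{ij}\otimes a)]_{ij}$. We write $\cK(\cdot)$ and $\cB(\cdot)$ for the compact and the adjointable operators on Hilbert modules.

\subsection{Sequence algebras}
We put $X_\infty:=\ell^\infty(X)/c_0(X)$, and denote elements by representing sequences $(x_k)$. By a \emph{diagonal argument} we mean the following standard principle. If countably many conditions $\limsup_kf^{(j)}_k(x_k)=0$ can be met approximately, finitely many at a time, then they can all be met exactly.

A \emph{reindexing} is a map $\eta:\bN\to\bN$ with $\eta(k)\to\infty$. It acts by $\eta^*(x_k):=(x_{\eta(k)})$.

\subsection{Absorption and $KK$-theory}
A Kirchberg algebra is a separable, simple, nuclear, purely infinite C*-algebra. We use the following known results.

\begin{enumerate}[label=(F\arabic*)]
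\item\label{F:Sark} An inclusion $\sA$ is $\cD$-stable if and only if $\cD$ embeds unitally into $(A_0)_\omega\cap A_1'$ \cite[Theorem 4.5]{Sarkowicz}.
\item\label{F:Cuntz} If a C*-algebra contains a full properly infinite projection, then every $K_0$-class is represented by such a projection. Two such projections with the same class are Murray--von Neumann equivalent \cite{Cuntz81}, \cite[Proposition 4.1.4]{Rordam}.
\item\label{F:KP} Between unital Kirchberg algebras, every unit-preserving $KK$-class is induced by a unital embedding. The embedding is unique up to asymptotic unitary equivalence, and can be taken to be an isomorphism if the class is invertible. Every separable nuclear algebra is $KK$-equivalent to a unital Kirchberg algebra with $[1]=0$. Every countable triple $(K_0,[1],K_1)$ is realized by a unital Kirchberg algebra satisfying the UCT. See \cite{Kirchberg,Phillips,Rordam}.
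\item\label{F:Higson} A stable, split exact functor from separable C*-algebras to abelian groups is homotopy invariant and factors through $KK$ \cite{Higson87,Higson88}. Natural transformations of such functors commute with the action of $KK$.
\item\label{F:KR} If $N$ is unital, simple and nuclear, every c.p.\ map $N\to M_n(N)$ is a limit of finite sums of maps $a\mapsto v^*av$ with $v\in M_{1,n}(N)$ \cite[Proposition 4.2]{KR}.
\item\label{F:Pimsner} The inclusion of a separable algebra into the Toeplitz--Pimsner algebra of a countably generated correspondence with injective left action is a $KK$-equivalence \cite{Pimsner}.
\end{enumerate}

\section{Correspondences and weak Morita equivalence}\label{sec:corr}

\begin{defn}
A \emph{correspondence} $E:\sA\to\sD$ consists of a countably generated Hilbert $D_0$-module $E_0$ and a unital *-homomorphism
\begin{equation}
\theta_E:A_1\to\cB(E_1),\qquad E_1:=E_0\otimes_{D_0}D_1,
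\end{equation}
such that $\theta_E(A_0)\subseteq\cB(E_0)$. Here $\cB(E_0)\subseteq\cB(E_1)$ via $T\mapsto T\otimes1$. The \emph{coefficients} of $E$ are the c.p.\ maps
\begin{equation}
\sA\to M_n(\sD),\qquad a\mapsto v^*\theta_E(a)v,\qquad v\in\cK(D_0^n,E_0).
\end{equation}
A map $\psi$ defined on $M_m(\sA)$ is called a coefficient if $\psi^\flat$ is one.
\end{defn}

A morphism $\phi:\sA\to\sD$ is a correspondence with module $D_0$. We write $E^\infty$ for the sum of countably many copies of $E$.

Correspondences $E:\sA\to\sB$ and $F:\sB\to\sC$ compose to $E\otimes F:\sA\to\sC$, with module $E_0\otimes_{B_0}F_0$. The left action is defined because $E_0\otimes_{B_0}F_1=E_1\otimes_{B_1}F_1$. Evaluating on finite sums of elementary tensors shows that the coefficients of $E\otimes F$ are, up to limits, the maps
\begin{equation}\label{eq:comp}
\sA\xrightarrow{\ \phi\ }M_n(\sB)\xrightarrow{\ \psi\ }M_m(\sC),
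\end{equation}
where $\phi$ is a coefficient of $E$ and $\psi$ is a coefficient of $F$.

\begin{defn}\label{def:wme}
We write $E\prec E'$ if every coefficient of $E$ is a limit of coefficients of $(E')^\infty$. We write $E\sim E'$ if $E\prec E'\prec E$. A \emph{weak Morita equivalence} is a pair of correspondences $E:\sA\to\sB$, $F:\sB\to\sA$ with
\begin{equation}
E\otimes F\sim\id_\sA\qquad\text{and}\qquad F\otimes E\sim\id_\sB.
\end{equation}
\end{defn}

The relation $\prec$ is transitive, and by \eqref{eq:comp} it is preserved by composition on either side. Hence weak Morita equivalence is an equivalence relation.

A correspondence $E:\sA\to\sD$ is \emph{universal} if $E\simeq E^\infty$ and $E'\prec E$ for all $E':\sA\to\sD$. Universal correspondences exist. Indeed, the set of all coefficients of all correspondences is separable, so we may take a suitable countable direct sum.

\begin{lemma}\label{lem:tensor}
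If $N$ is unital, separable, simple and nuclear, then $\sA$ and $\sA\otimes N$ are weakly Morita equivalent.
\end{lemma}
\begin{proof}
Let $J:\bC\to N$ be the unital morphism and $H:N\to\bC$ a universal correspondence. Clearly $J\otimes H\sim\id_\bC$. Every c.p.\ map $N\to M_n$ is a limit of coefficients of $H$, and every c.p.\ map $M_n\to N$ is a coefficient of $J^\infty$. So nuclearity gives $\id_N\prec H\otimes J$. The reverse containment is \ref{F:KR}. Now take exterior tensor products with $\id_\sA$.
\end{proof}

\begin{lemma}\label{lem:onestep}
Let $\sB$ be $\cO_\infty$-stable, $\phi:\sA\to\sB$ a morphism and $G\prec\phi$. Then each coefficient of $G$ is a limit of maps $c^*\phi(\cdot)c$ with $c\in M_{1,n}(B_0)$.
\end{lemma}
\begin{proof}
By \ref{F:Sark} there are elements $t_l\in B_0$ which are approximately isometries with orthogonal ranges, and which almost commute with a given finite subset of $B_1$. A finite sum $\sum_lc_l^*\phi(\cdot)c_l$ is then approximated by taking $c=\sum_lt_lc_l$.
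\end{proof}

\section{Relative intertwinings and $\cO_2$-stable inclusions}\label{sec:O2}

\subsection{Relative intertwinings}
We need two standard intertwining arguments, with the subalgebras kept track of. For the first, see \cite[Corollary 2.3.4]{Rordam}. For the second, see \cite[Theorem 4.3]{Gabe20}.

\begin{lemma}\label{lem:elliott}
Let $\phi:\sA\to\sB$ and $\psi:\sB\to\sA$ be morphisms such that $\psi\phi$ and $\phi\psi$ are approximately unitarily equivalent to the identities. Then $\sA\simeq\sB$.
\end{lemma}
\begin{proof}
Choose inductively $\phi_n=\Ad u_n\circ\phi$ and $\psi_n=\Ad v_n\circ\psi$, with $u_n\in B_0$ and $v_n\in A_0$, so that $\psi_n\phi_n$ and $\phi_{n+1}\psi_n$ are within $2^{-n}$ of the identities on increasing finite sets. We take these sets to have dense union and to contain the images of the earlier sets. The choice is possible because $\phi$ and $\psi$ preserve the subalgebras. Then $(\phi_n)$ and $(\psi_n)$ converge to mutually inverse morphisms.
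\end{proof}

An \emph{approximate morphism} from $\sA$ to $\sD$ is a unital *-homomorphism
\begin{equation}
\Phi:A_1\to\prod_kM_{N_k}(D_1)\Big/\bigoplus_kM_{N_k}(D_1)
\end{equation}
which sends $A_0$ into the corresponding algebra built from $D_0$. The sizes $N_k$ need not be bounded. Unitary equivalence of approximate morphisms is implemented by matrices over $D_0$.

\begin{lemma}\label{lem:reindex}
Let $\Phi$ be an approximate morphism from $\sA$ to $\sB$ with all $N_k=1$. If $\Phi$ is unitarily equivalent to $\eta^*\Phi$ for every reindexing $\eta$, then it is unitarily equivalent to a morphism $\sA\to\sB$.
\end{lemma}
\begin{proof}
Represent $\Phi$ by maps $\Phi_k:A_1\to B_1$ sending $A_0$ into $B_0$. Given a finite $\cF\subseteq A_1$ and $\ee>0$, there is $m$ with the following property: for all $k,l\ge m$, some unitary $u\in B_0$ satisfies $u\Phi_l(a)u^*\approx_\ee\Phi_k(a)$ for $a\in\cF$. Otherwise the exceptional pairs $(k,l)$ would define two inequivalent reindexings of $\Phi$.

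So there are $k_1<k_2<\cdots$ and unitaries $u_j\in B_0$ such that $\Ad(u_1\cdots u_j)\Phi_{k_j}$ converges on a countable dense $\mathbb Q[i]$-*-subalgebra meeting $A_0$ densely. The limit extends to a morphism. It is unitarily equivalent to $(\Phi_{k_j})_j$, and hence to $\Phi$.
\end{proof}

\subsection{Large projections}
For a correspondence $E:\sA\to\sD$, put
\begin{equation}
\cL(E):=\{x\in\cK(E_0)_\infty\mid x\theta_E(a)=\theta_E(a)x\text{ for all }a\in A_1\}.
\end{equation}
An approximate unit of $\cK(E_0)$ is one for $\cK(E_1)$. So $\cK(E_0)$ has an approximate unit which is quasicentral for $\theta_E(A_1)$. Passing to subsequences, we see that for each $x\in\cL(E)$ there is a positive contraction $e\in\cL(E)$ with $ex=x$.

An approximate morphism $\Phi$ is \emph{subordinate} to $E$ if there is a bounded sequence $W=(W_k)$, $W_k\in\cK(D_0^{N_k},E_0)$, with $W^*\theta_E(a)W=\Phi(a)$ for all $a$. Multiplicativity of $\Phi$ gives $\theta_E(a)W=W\Phi(a)$, so
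\begin{equation}
q_\Phi:=WW^*
\end{equation}
is a projection in $\cL(E)$. Its equivalence class does not depend on $W$, and we write $[\Phi]:=[q_\Phi]\in K_0(\cL(E))$. This class is additive under direct sums. Moreover, $q_\Phi$ and $q_\Psi$ are equivalent if and only if $\Phi$ and $\Psi$ are unitarily equivalent: a partial isometry $t$ corresponds to the unitary $W_\Psi^*tW_\Phi$. A morphism $\phi$ is subordinate to $E^\infty$ if and only if $\phi\prec E$.

Reindexings act on $\cL(E)$, and we call $x\in K_0(\cL(E))$ \emph{stationary} if all of them fix it. The inclusion $\cL(E)\subseteq\cK(E_0)_\infty$ induces a map
\begin{equation}\label{eq:rank}
K_0(\cL(E))\to\prod_kK_0(D_0)\Big/\bigoplus_kK_0(D_0).
\end{equation}
We call $x$ \emph{unital} if its image is the constant sequence $[1]$.

\emph{For the rest of this section, $\sB$ is $\cO_\infty$-stable, $E:\sA\to\sB$ and $F:\sB\to\sA$ form a weak Morita equivalence, $E\simeq E^\infty$, and $\theta:=\theta_E$.} Since $\id_\sB\prec F\otimes E$, the module $E_0$ is full. It therefore contains $\ell^2(B_0)$ as a direct summand, and Kasparov's stabilization theorem gives $E_0\simeq\ell^2(B_0)$.

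\begin{defn}
A positive contraction $h\in\cL(E)$ is \emph{large} if for every coefficient $\chi:\sA\to M_n(\sB)$ of $E$ there is $w\in\cK(B_0^n,E_0)_\infty$ such that
\begin{equation}
hw=w\qquad\text{and}\qquad w^*\theta(a)w=\chi(a)\quad(a\in A_1).
\end{equation}
\end{defn}

A quasicentral approximate unit defines a large element, since we may take $w$ constant. The next lemma is where the weak inverse $F$ replaces nuclearity.

\begin{lemma}\label{lem:SI}
Let $h,e\in\cL(E)$ be positive contractions with $h$ large. Then there is $s\in\cL(E)$ with $s^*s=e$ and $hs=s$.
\end{lemma}
\begin{proof}
Fix a finite set $\cF\subseteq A_1$ containing $1$, and $0<\ee<1$. We have $\id_\sA\prec E\otimes F$ and $E\simeq E^\infty$. So by \eqref{eq:comp} there are a coefficient $\chi:\sA\to M_n(\sB)$ of $E$ and a coefficient $\psi:M_n(\sB)\to\sA$ of $F$ with
\begin{equation}
\psi\chi(a)\approx_\ee a\qquad(a\in\cF).
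\end{equation}
Let $w$ be given by the largeness of $h$ for $\chi$. Lift $e$ to positive contractions $e_k\in\cK(E_0)$, and consider
\begin{equation}
\psi_k:M_n(B_1)\to\cK(E_1),\qquad\psi_k(x):=e_k^{1/2}\theta(\psi(x))e_k^{1/2}.
\end{equation}
Since $e_k^{1/2}$ is compact, it is a norm limit of products $vg$ with $g\in\cK(E_0,B_0^m)$ and $v\in\cK(B_0^m,E_0)$. The map $v^*\theta(\psi(\cdot))v$ is a coefficient of $F\otimes E$, and $F\otimes E\prec\id_\sB$. By Lemma \ref{lem:onestep} it is a limit of maps $x\mapsto c^*xc$ with $c\in M_{n,m}(B_0)$. Hence there is $d_k\in\cK(E_0,B_0^n)$ with
\begin{equation}
d_k^*xd_k\approx_{1/k}\psi_k(x)\qquad(x\in\chi(\cF)\cup\{1\}).
\end{equation}
The case $x=1$ shows that $d=(d_k)$ is bounded. Put $s:=wd\in\cK(E_0)_\infty$. Then $hs=s$, and for $a\in\cF$,
\begin{equation}
s^*\theta(a)s=d^*\chi(a)d=e^{1/2}\theta(\psi\chi(a))e^{1/2}\approx_\ee e\theta(a).
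\end{equation}
In particular $\|s\|^2\le2$. A diagonal argument now gives $s$ with $hs=s$ and $s^*\theta(a)s=e\theta(a)$ for all $a$. Expanding $(\theta(a)s-s\theta(a))^*(\theta(a)s-s\theta(a))$ gives $0$, so $s\in\cL(E)$.
\end{proof}

\begin{lemma}\label{lem:large}
The algebra $\cL(E)$ contains a large projection. A projection in $\cL(E)$ is large if and only if it is full and properly infinite.
\end{lemma}
\begin{proof}
Let $S_1,S_2\in\cB(E_0)$ be isometries with orthogonal ranges which commute with $\theta(A_1)$. Conjugating a large element by them gives orthogonal large elements $h,h'$. Choose a positive contraction $e\in\cL(E)$ acting as a unit on both, and take $s$ from Lemma \ref{lem:SI} for $h$ and $e$.

Then $es=ehs=s$, so $s$ is a scaling element in the sense of \cite{BC}, and $v:=s+(1-e)^{1/2}$ is an isometry in the unitization. Since $s^*h'=s^*hh'=0$, we have $v^*h'=0$. Thus $q:=1-vv^*\in\cL(E)$ is a projection with $qh'=h'$, and so it is large.

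Let $q$ be any large projection. By Lemma \ref{lem:SI}, every positive contraction has the form $s^*qs$, so $q$ is full. Applying the lemma to $S_1qS_1^*+S_2qS_2^*$ shows that $q$ is properly infinite. Conversely, if $q'$ is full and properly infinite, there is $t\in\cL(E)$ with $t^*t=q$ and $q't=t$. Replacing $w$ by $tw$ shows that $q'$ is large.
\end{proof}

\subsection{Existence and uniqueness}

\begin{prop}\label{prop:core}
With the standing assumptions, the following hold.
\begin{enumerate}
\item If $\phi\sim E$ is a morphism, then $q_\phi$ is large.
\item Morphisms $\phi,\phi'\sim E$ with $[\phi]=[\phi']$ in $K_0(\cL(E))$ are approximately unitarily equivalent.
\item Every unital stationary $x\in K_0(\cL(E))$ equals $[\phi]$ for some morphism $\phi\sim E$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Write $q_\phi=WW^*$, and let $\chi$ be a coefficient of $E$. By Lemma \ref{lem:onestep} there are $c_k$ with $c_k^*\phi(\cdot)c_k\to\chi$. Take $w=(W_kc_k)$.

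(2) This follows from (1), Lemma \ref{lem:large} and \ref{F:Cuntz}.

(3) By Lemma \ref{lem:large} and \ref{F:Cuntz}, $x=[q]$ for a large projection $q$. Lift $q$ to projections $q_k\in\cK(E_0)\simeq B_0\otimes\cK(\ell^2)$. The module $E_0$ has two orthonormal vectors. Applying largeness to their coefficient gives $1\oplus1\precsim q_k$ for large $k$. Also $q_k\precsim1$, because $1\in B_0$ is properly infinite. So $q_k$ is eventually full and properly infinite.

As $x$ is unital, \ref{F:Cuntz} gives $W_k\in\cK(B_0,E_0)$ with $W_k^*W_k=1$ and $W_kW_k^*=q_k$ for large $k$. Then $\Phi:=W^*\theta(\cdot)W$ is an approximate morphism with $q_\Phi=q$.

For a reindexing $\eta$, the projection $\eta^*q$ is large and has class $x$. So it is equivalent to $q$, which means that $\eta^*\Phi$ is unitarily equivalent to $\Phi$. By Lemma \ref{lem:reindex} we may change $W$ by a unitary so that $\Phi$ is a morphism $\phi$. Then $\phi\prec E$ and $[\phi]=x$. Finally, let $\chi$ and $w$ be as in the definition of largeness for $q$. Then $c:=W^*w$ satisfies $c^*\phi(\cdot)c=\chi$. Hence $E\prec\phi$.
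\end{proof}

\begin{theorem}\label{thm:O2}
Two inclusions $\sA,\sB$ are weakly Morita equivalent if and only if $\sA\otimes\cO_2\simeq\sB\otimes\cO_2$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:tensor}, it suffices to show that weakly Morita equivalent $\cO_2$-stable inclusions $\sA,\sB$ are isomorphic. They are $\cO_\infty$-stable, since $\cO_2\simeq\cO_2\otimes\cO_\infty$. Let $(E,F)$ be a weak Morita equivalence with $E\simeq E^\infty$ and $F\simeq F^\infty$.

We claim that $K_0(\cL(E))=0$. Let $q=(q_k)\in\cL(E)$ be a projection, and identify $\cK(E_1)$ with $B_1\otimes\cK(\ell^2)$. Since $\sB$ is $\cO_2$-stable, there are Cuntz isometries $t_{1,k},t_{2,k}\in B_0$ such that $t_{i,k}\otimes1$ commutes up to $1/k$ with $q_k$, and with $q_k\theta(a)$ for $a$ in the $k$th of an increasing sequence of finite sets with dense union. The sequences $((t_{i,k}\otimes1)q_k)_k$ generate a unital copy of $\cO_2$ in $q\cL(E)q$. So $[q]=0$. The claim now follows from Lemma \ref{lem:large} and \ref{F:Cuntz}.

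Since also $K_0(B_0)=0$, the zero class is unital and stationary. Proposition \ref{prop:core}(3) gives a morphism $\phi\sim E$, and by symmetry there is a morphism $\psi\sim F$. Then $\psi\phi\sim E\otimes F\sim\id_\sA$. Apply the claim and Proposition \ref{prop:core}(2) to the weak Morita equivalence $(\id_\sA^\infty,\id_\sA)$. It follows that $\psi\phi$ is approximately unitarily equivalent to $\id_\sA$. The same holds for $\phi\psi$, and Lemma \ref{lem:elliott} applies.
\end{proof}

\section{Cp-inner inclusions}\label{sec:inner}

\subsection{Classification of morphisms}

\begin{defn}
An inclusion $\sA$ is
\begin{enumerate}
\item \emph{cp-inner} if every c.p.\ map $\sA\to M_n(\sA)$ is a limit of maps $a\mapsto v^*av$ with $v\in M_{1,n}(A_0)$;
\item \emph{dilatable} if every c.p.\ map $\sA\to M_n(\sD)$, for any $\sD$, is a limit of coefficients of correspondences $\sA\to\sD$.
\end{enumerate}
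Inclusions $\sA,\sB$ are \emph{cp-equivalent} if $\id_\sA$ is a limit of compositions of c.p.\ maps $\sA\to M_n(\sB)\to\sA$, and likewise with $\sA$ and $\sB$ exchanged.
\end{defn}

Single algebras are dilatable, by the Stinespring--Kasparov construction.

\begin{lemma}\label{lem:innerbasic}
A cp-inner inclusion is $\cO_\infty$-stable, and both of its algebras are simple and purely infinite.
\end{lemma}
\begin{proof}
Approximating $a\mapsto a\oplus a$ gives two isometries with orthogonal ranges in $(A_0)_\omega\cap A_1'$. So this algebra contains $\cO_\infty$ unitally, and \ref{F:Sark} applies. Given a positive $a\in A_1$ of norm one, take a state $\rho$ with $\rho(a)=1$. Approximating $\rho(\cdot)1$ gives $v\in A_0$ with $v^*av$ invertible.
\end{proof}

Conversely, unital Kirchberg algebras are cp-inner by \ref{F:KR}, Kirchberg's $\cO_\infty$-absorption theorem \cite[Theorem 7.2.6]{Rordam} and Lemma \ref{lem:onestep}.

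For inclusions $\sA,\sD$, define
\begin{equation}
\Lambda(\sA,\sD):=\varinjlim_EK_0(\cL(E)),
\end{equation}
where correspondences $\sA\to\sD$ are directed by inclusion as direct summands. The connecting maps are well defined, because two embeddings of $E$ in $E'$ differ by a partial isometry which multiplies $\cL(E')$. Classes of subordinate approximate morphisms, stationary classes and unital classes all make sense in $\Lambda(\sA,\sD)$.

Restricting correspondences along a morphism $\phi:\sA\to\sB$ gives a map
\begin{equation}
\phi^*:\Lambda(\sB,\sD)\to\Lambda(\sA,\sD),\qquad\text{with}\quad\phi^*[\Psi]=[\Psi\phi].
\end{equation}

\begin{prop}\label{prop:inner}
Let $\sA,\sB$ be cp-inner, dilatable and cp-equivalent. Let $E:\sA\to\sB$ and $F:\sB\to\sA$ be universal.
\begin{enumerate}
\item The pair $(E,F)$ is a weak Morita equivalence, and $K_0(\cL(E))\to\Lambda(\sA,\sB)$ is an isomorphism.
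\item Every unital stationary class in $\Lambda(\sA,\sB)$ is $[\phi]$ for a morphism $\phi\sim E$.
\item If $\phi\sim E$ and $\psi\sim F$ are morphisms with $[\psi\phi]=[\id_\sA]$ and $[\phi\psi]=[\id_\sB]$, then $\sA\simeq\sB$.
\end{enumerate}
\end{prop}
\begin{proof}
Cp-equivalence, dilatability and \eqref{eq:comp} give $\id_\sA\prec E\otimes F$. Cp-innerness gives the reverse containment. The same holds for $F\otimes E$.

The universal correspondences $E'$ containing $E$ as a summand are cofinal. Each coefficient of such an $E'$ is a limit of coefficients of $E$. So, by a diagonal argument, a large projection $q\in\cL(E)$ is also large in $\cL(E')$. Thus $q\cL(E)q=q\cL(E')q$ is a full corner of both algebras. This proves (1).

Now (2) is Proposition \ref{prop:core}(3). For (3), note that $\psi\phi\sim\id_\sA$ and that $\id_\sA^\infty$ is universal. By (1) with $\sB=\sA$, and Proposition \ref{prop:core}(2), $\psi\phi$ is approximately unitarily equivalent to $\id_\sA$. The same holds for $\phi\psi$. Apply Lemma \ref{lem:elliott}.
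\end{proof}

\subsection{Existence of cp-inner inclusions}
The following construction is a relative, non-nuclear version of one due to Kumjian \cite{Kumjian}.

\begin{prop}\label{prop:toeplitz}
Let $\sP$ be dilatable. There are a cp-inner inclusion $\sT$, an injective morphism $\sP\to\sT$ and a c.p.\ left inverse $\bE:\sT\to\sP$ such that $\sP$ and $\sT$ are cp-equivalent and both maps $P_i\to T_i$ are $KK$-equivalences.
\end{prop}
\begin{proof}
Let $G:\sP\to\sP$ be universal and contain $\id_\sP^\infty$ as a summand. Then $G_0\simeq\ell^2(P_0)$. Let $T_i$ be the Toeplitz--Pimsner algebra of $G_i$. The Fock module of $G_1$ is induced from that of $G_0$. Hence $T_0\subseteq T_1$, and the Fock modules form a correspondence $\Omega:\sT\to\sP$. Let $\bE$ be its vacuum coefficient, and let $J:\sP\to\sT$ be the inclusion. The assertion on $KK$-theory is \ref{F:Pimsner}.

Let $s_1,s_2,\dots\in T_0$ be the creation operators of an orthonormal basis of $G_0$, and write $s_\mu$ for words in them. The elements $s_\alpha as_\beta^*$ with $a\in P_1$ span a dense subspace of $T_1$. Up to limits, the coefficients of $\Omega\otimes J$ are the finite sums
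\begin{equation}\label{eq:fock}
x\mapsto\sum_{\mu,\nu}y_\mu^*\,\bE(s_\mu^*xs_\nu)\,y_\nu,\qquad y_\mu\in M_{1,n}(T_0).
\end{equation}

\emph{Step 1: $\id_\sT\prec\Omega\otimes J$.} In $T_0^{**}$ put
\begin{equation}
p_k:=\sum_{|\mu|=k}s_\mu s_\mu^*,\qquad p_\infty:=\inf_kp_k,\qquad r:=1-p_1.
\end{equation}
These projections commute with $P_1$, and $p_ks_i=s_ip_{k-1}$. So $p_\infty$ is central in $T_1^{**}$. The projections $s_\mu rs_\mu^*$ are orthogonal with sum $1-p_\infty$, and $ryr=r\bE(y)r$ for $y\in T_1$. Therefore
\begin{equation}
\sum_{\mu,\nu}s_\mu r\,\bE(s_\mu^*xs_\nu)\,rs_\nu^*=(1-p_\infty)x.
\end{equation}
Now let $x=s_\alpha as_\beta^*$. If $|\mu|-|\alpha|=|\nu|-|\beta|\ge0$, then $s_\mu^*xs_\nu\in P_1$. In all other cases $\bE(s_\mu^*xs_\nu)=0$. So for large $N$,
\begin{equation}
\frac1N\sum_{|\mu|,|\nu|<N}s_\mu p_\infty\,\bE(s_\mu^*xs_\nu)\,p_\infty s_\nu^*=\frac{N-\max(|\alpha|,|\beta|)}{N}\,p_\infty x.
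\end{equation}
Add these two formulas, truncate the sums, and apply Kaplansky's density theorem to $r,p_\infty\in T_0^{**}$. We find that, on the dense subspace above, the identity is a point-weak limit of sums of maps \eqref{eq:fock}. By convexity it is a point-norm limit there. Since this subspace contains $1$, the approximating c.p.\ maps are bounded, and Step 1 follows. Together with $\bE J=\id_\sP$, it gives the cp-equivalence.

\emph{Step 2: $\sT$ is cp-inner.} Let $\chi:\sT\to M_n(\sT)$ be c.p. Apply Step 1 before and after $\chi$. This exhibits $\chi$ as a limit of compositions
\begin{equation}
\sT\to M_k(\sP)\to M_l(\sP)\to M_n(\sT),
\end{equation}
in which the first map is a coefficient of $\Omega^\infty$ and the last is a coefficient of $J$. By dilatability, the middle map is a limit of coefficients of $G$. The coefficients of $G$ are implemented by creation operators in $T_0$, so $G\otimes J\prec J$. Hence $\chi$ is a limit of sums of maps \eqref{eq:fock}.

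Let $r_1,r_2,\dots\in T_0$ be the creation operators of the unit vectors in the summand $\id_\sP^\infty$. They commute with $P_1$, and $r_i^*s_j\to0$ as $i\to\infty$. Thus
\begin{equation}
r_i^*xr_j-\delta_{ij}\bE(x)\to0\qquad(i,j\to\infty,\ x\in T_1).
\end{equation}
So \eqref{eq:fock} is approximated by $v^*xv$ with $v=\sum_\nu s_\nu r_iy_\nu$ and $i$ large. For a finite sum of such maps, add the corresponding $v$'s, using distinct large indices $i$.
\end{proof}

\subsection{The Kirchberg--Phillips theorem without nuclearity}
For single algebras, the definitions of $\cL(E)$ and $\Lambda(A,D)$ make sense for non-unital separable $D$. The assignment $E\mapsto E\otimes_DD'$ makes $\Lambda(A,\cdot)$ a functor.

\begin{lemma}\label{lem:functor}
The functor $\Lambda(A,\cdot)$ is stable and split exact.
\end{lemma}
\begin{proof}
The corner embedding $D\to D\otimes\cK(\ell^2)$ induces an equivalence between the categories of correspondences, which preserves compact operators. This gives stability.

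Let $0\to I\to D\to Q\to0$ be a split extension, and let $E:A\to D$ be a correspondence. The sequence
\begin{equation}\label{eq:exact}
0\to\cL(EI)\to\cL(E)\to\cL(E\otimes_DQ)\to0
\end{equation}
is exact. Only surjectivity needs proof. Suppose that $x\in\cK(E)_\infty$ commutes with $\theta_E(A)$ modulo $\cK(EI)_\infty$. Let $e$ be a sufficiently fast subsequence of an approximate unit of $\cK(EI)$ which is quasicentral for $\theta_E(A)$. Then $(1-e)x\in\cL(E)$, and it has the same image as $x$.

Every correspondence over $I$ has the form $EI$: regard it as a $D$-module. By the splitting, every correspondence over $Q$ has the form $E\otimes_DQ$. Now take the direct limit of the $K$-theory sequences of \eqref{eq:exact}. The map $\Lambda(A,I)\to\Lambda(A,D)$ so obtained is the functorial one, as one sees from the cofinal family of correspondences $E\oplus EI$. The splitting makes the quotient maps surjective in both degrees. Hence $0\to\Lambda(A,I)\to\Lambda(A,D)\to\Lambda(A,Q)\to0$ is split exact.
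\end{proof}

\begin{theorem}\label{thm:KP}
The following hold for unital separable C*-algebras.
\begin{enumerate}
\item Cp-inner algebras $A,B$ are isomorphic if and only if they are cp-equivalent and there is an invertible $\kappa\in KK(A,B)$ with $\kappa_*[1]=[1]$.
\item Every algebra is cp-equivalent, and $KK$-equivalent in a unit-preserving way, to a unique cp-inner algebra.
\item In each cp-equivalence class, the cp-inner algebras satisfying the UCT are classified by $(K_0,[1],K_1)$, and all countable values occur.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Only sufficiency needs proof. By Lemma \ref{lem:functor} and \ref{F:Higson}, $KK$ acts on $\Lambda(A,\cdot)$ and on $\Lambda(B,\cdot)$. Reindexings, the map \eqref{eq:rank} and the maps $\phi^*$ are natural transformations, so they commute with this action. It follows that
\begin{equation}
x:=\kappa_*[\id_A]\in\Lambda(A,B)\qquad\text{and}\qquad y:=\kappa^{-1}_*[\id_B]\in\Lambda(B,A)
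\end{equation}
are stationary and unital. Take $\phi,\psi$ from Proposition \ref{prop:inner}(2) with $[\phi]=x$ and $[\psi]=y$. Then
\begin{equation}
[\psi\phi]=\phi^*\kappa_*^{-1}[\id_B]=\kappa_*^{-1}\phi^*[\id_B]=\kappa_*^{-1}[\phi]=[\id_A].
\end{equation}
Symmetrically $[\phi\psi]=[\id_B]$. Proposition \ref{prop:inner}(3) gives $A\simeq B$.

(2) Existence is Proposition \ref{prop:toeplitz}, and uniqueness is (1).

(3) Under the UCT, an isomorphism of $K$-theory lifts to a $KK$-equivalence. So classification follows from (1). For the range, let $S$ belong to the given class, and let $N$ be a unital UCT Kirchberg algebra with the desired invariant. The algebra $(S\otimes\cO_2)\oplus N$ is cp-equivalent to $S$. Its projection onto $N$ is a unital $KK$-equivalence. Apply (2) to this algebra.
\end{proof}

\section{Sharp inclusions}\label{sec:sharp}

\subsection{Index two in the bidual}
Let $\Delta:=(\bC\subseteq\bC^2)$, so that $M_m(\Delta)$ is the diagonal inclusion $M_m\subseteq M_m\oplus M_m$. Call $\sA$ \emph{$\Delta$-nuclear} if $\id_\sA$ is a limit of compositions of c.p.\ maps
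\begin{equation}
\sA\xrightarrow{\ \alpha\ }M_m(\Delta)\xrightarrow{\ \beta\ }\sA.
\end{equation}
These compositions form a convex cone.

A c.p.\ map $\beta:M_m(\Delta)\to\sD$ is determined by two Choi matrices $b_0,b_1\in M_m(D_1)_+$, subject only to $b:=b_0+b_1\in M_m(D_0)$. Call $\beta$ \emph{regular} if
\begin{equation}\label{eq:regular}
b_0=cxc\qquad\text{and}\qquad b_1=c(1-x)c
\end{equation}
for some $c\in M_m(D_0)_+$ and some positive contraction $x\in M_m(D_1)$. Regular maps are dense: take $c=b^{1/2}$ and $x=(b+\ee)^{-1/2}b_0(b+\ee)^{-1/2}$. For an inclusion of von Neumann algebras, every such $\beta$ is regular.

\begin{lemma}\label{lem:index2}
A proper inclusion $\sA$ is $\Delta$-nuclear if and only if $A_1$ is nuclear and $A_0^{**}$ is the fixed point algebra of an automorphism $\sigma$ of $A_1^{**}$ of order two.
\end{lemma}
\begin{proof}
Suppose that $\beta_n\alpha_n\to\id_\sA$. Then $A_1$ is nuclear. Let $f$ exchange the two summands of $M_m\oplus M_m$, and let $\sigma:A_1\to A_1^{**}$ be a point-weak* cluster point of the maps $\beta_nf\alpha_n$. Extend $\sigma$ normally to $A_1^{**}$. It is u.c.p., it fixes $A_0^{**}$ pointwise, and $\sigma(a)+a\in A_0^{**}$ for all $a$. Applying $\sigma$ to $\sigma(a)+a$ gives $\sigma^2=\id$. So $\sigma$ is an automorphism, and its fixed point algebra is $A_0^{**}$.

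Conversely, $A_1^{**}$ is semidiscrete. Let $\beta\alpha\to\id$ be a point-weak* approximation through matrix algebras, and put
\begin{equation}
\tilde\alpha(a):=(\alpha(a),\alpha\sigma(a)),\qquad\tilde\beta(y,z):=\tfrac12(\beta(y)+\sigma\beta(z)).
\end{equation}
These are c.p.\ maps $\sA\to M_m(\Delta)\to(A_0^{**}\subseteq A_1^{**})$, and $\tilde\beta\tilde\alpha(a)\to a$ weak*. Write $\tilde\beta$ as in \eqref{eq:regular} and apply Kaplansky's density theorem to $c$ and $x$. This shows that $\tilde\beta$ is a point-weak* limit of c.p.\ maps into $\sA$. By convexity, $\sA$ is $\Delta$-nuclear.
\end{proof}

Thus an inclusion is sharp exactly when it is proper, cp-inner and $\Delta$-nuclear. In that case $A_0$ is nuclear too, so both algebras are Kirchberg algebras by Lemma \ref{lem:innerbasic}.

\begin{lemma}\label{lem:delta}
Let $\sA$ be $\Delta$-nuclear.
\begin{enumerate}
\item The inclusion $\sA$ is dilatable.
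\item Every approximate morphism from $\sA$ to $\sD$ is subordinate to any universal correspondence $E:\sA\to\sD$.
\item If $\sA$ is proper, it is cp-equivalent to $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A c.p.\ map $\alpha:\sA\to M_m(\Delta)$ is a pair of c.p.\ maps $A_1\to M_m$ which agree on $A_0$. Their Stinespring spaces decompose, as representations of $A_0$, as $H_i=H\oplus K_i$. Here $H$ is the Stinespring space of the common restriction. Put $\Pi:=(H_0\oplus H_1)^\infty$. Then $K_i\oplus\Pi\simeq\Pi$ as representations of $A_0$. So $H_0\oplus\Pi$ and $H_1\oplus\Pi$ are identified by an $A_0$-linear unitary which is the identity on $H$. This gives a correspondence $\sA\to\Delta$ with $\alpha$ as a coefficient.

Next, a regular map $M_m(\Delta)\to M_n(\sD)$ is a coefficient of the correspondence $\Delta\to\sD$ given by the projection
\begin{equation}
\begin{pmatrix}x&(x-x^2)^{1/2}\\(x-x^2)^{1/2}&1-x\end{pmatrix}.
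\end{equation}
Any c.p.\ map $\chi:\sA\to M_n(\sD)$ is a limit of maps $(\chi\beta)\alpha$, so (1) follows from \eqref{eq:comp}.

(2) On a finite set, $\Phi$ is close to $(\Phi\beta)\alpha$, and $\Phi\beta$ is close to a regular map. The elements $c$ and $x$ in \eqref{eq:regular} lift to bounded sequences of the same kind. Hence $\Phi$ is approximately represented by a bounded sequence of c.p.\ maps $\sA\to M_{N_k}(\sD)$. By (1), each of these is a limit of coefficients of $E$. Apply a diagonal argument.

(3) There is a self-adjoint functional of norm $2$ on $A_1$ which vanishes on $A_0$. Its Jordan decomposition gives states $\rho_0,\rho_1$ which agree on $A_0$ and satisfy $\|\rho_0-\rho_1\|=2$. Choose a positive contraction $x\in A_1$ with $\rho_0(x)$ close to $1$ and $\rho_1(x)$ close to $0$. The map $(\lambda,\mu)\mapsto\lambda x+\mu(1-x)$, followed by $(\rho_0,\rho_1)$, is close to $\id_\Delta$.
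\end{proof}

In particular, Proposition \ref{prop:inner} applies to any two sharp inclusions, and every approximate morphism between them has a class in $\Lambda$.

\subsection{Uniqueness}
Homotopy invariance follows from a familiar cancellation trick, because the matrix sizes are allowed to grow.

\begin{lemma}\label{lem:homotopy}
Let $\sA$ be $\Delta$-nuclear. For each $k$, let $(\Phi_{k,s})_{s\in[0,1]}$ be a continuous path of unital *-homomorphisms $A_1\to D_1$. Suppose that
\begin{equation}
\lim_k\sup_s\operatorname{dist}(\Phi_{k,s}(a),D_0)=0\qquad(a\in A_0).
\end{equation}
Then $[(\Phi_{k,0})_k]=[(\Phi_{k,1})_k]$ in $\Lambda(\sA,\sD)$.
\end{lemma}
\begin{proof}
Choose $N_k$ so large that the maps at consecutive points of $\frac1{N_k}\bZ\cap[0,1]$ are within $1/k$ of each other on the $k$th of an increasing sequence of finite sets with dense union. Let $\Xi$ be the approximate morphism with coordinates $\bigoplus_{0<j<N_k}\Phi_{k,j/N_k}$. Then
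\begin{equation}
(\Phi_{k,0})_k\oplus\Xi=\Xi\oplus(\Phi_{k,1})_k
\end{equation}
as approximate morphisms. Cancel $[\Xi]$.
\end{proof}

\begin{theorem}\label{thm:sharpunique}
Sharp inclusions $\sA,\sB$ are isomorphic if and only if there are unit-preserving $KK$-equivalences from $A_i$ to $B_i$, $i=0,1$, which intertwine the $KK$-classes of the inclusion maps.
\end{theorem}
\begin{proof}
Only sufficiency needs proof. By \ref{F:KP}, the equivalences are induced by isomorphisms $f_i:A_i\to B_i$. Also by \ref{F:KP}, there is a continuous path of unitaries $(u_t)_{t\ge0}$ in $B_1$ such that the isomorphisms $\gamma_t:=\Ad u_t\circ f_1$ satisfy $\gamma_t|_{A_0}\to f_0$. Consequently $\gamma_t^{-1}|_{B_0}\to f_0^{-1}$.

A sequence $\mathbf t=(t_k)$ tending to infinity defines approximate morphisms
\begin{equation}
\gamma_{\mathbf t}:=(\gamma_{t_k})_k\qquad\text{and}\qquad\gamma^{-1}_{\mathbf t}:=(\gamma_{t_k}^{-1})_k.
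\end{equation}
By Lemma \ref{lem:homotopy}, their classes $x\in\Lambda(\sA,\sB)$ and $y\in\Lambda(\sB,\sA)$ do not depend on $\mathbf t$. So $x$ and $y$ are stationary, and they are clearly unital. Take $\phi,\psi$ from Proposition \ref{prop:inner}(2) with $[\phi]=x$ and $[\psi]=y$. For every $\mathbf s\to\infty$ we then have
\begin{equation}\label{eq:psiphi}
[\psi\phi]=\phi^*y=[\gamma_{\mathbf s}^{-1}\phi].
\end{equation}

Fix $\mathbf t$. The projections associated with $\phi\oplus\phi$ and $\gamma_{\mathbf t}\oplus\phi$ dominate a copy of $q_\phi$, so they are large. They have the same class, so they are equivalent. Hence a unitary $(w_k)\in M_2(B_0)_\infty$ conjugates $\phi\oplus\phi$ to $\gamma_{\mathbf t}\oplus\phi$. Choose $s_k\ge t_k$ so large that $\gamma_{s_k}^{-1}(w_k)$ is within $1/k$ of $M_2(A_0)$. Applying $\gamma_{s_k}^{-1}$ in each coordinate gives
\begin{equation}
2[\gamma_{\mathbf s}^{-1}\phi]=[\gamma_{\mathbf s}^{-1}\gamma_{\mathbf t}]+[\gamma_{\mathbf s}^{-1}\phi].
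\end{equation}
The paths $\gamma_s^{-1}\gamma_{t_k}$, for $s\in[t_k,s_k]$, satisfy the hypothesis of Lemma \ref{lem:homotopy}. So $[\gamma_{\mathbf s}^{-1}\gamma_{\mathbf t}]=[\id_\sA]$. With \eqref{eq:psiphi}, this gives $[\psi\phi]=[\id_\sA]$. By symmetry $[\phi\psi]=[\id_\sB]$, and Proposition \ref{prop:inner}(3) completes the proof.
\end{proof}

\subsection{Existence and permanence}

\begin{theorem}\label{thm:sharpexist}
Every unital embedding $\iota:B\to A$ of unital Kirchberg algebras is asymptotically unitarily equivalent to an embedding $\iota'$ such that $\iota'(B)\subseteq A$ is sharp.
\end{theorem}
\begin{proof}
We use the triangulated structure of $KK$ \cite{MeyerNest}. The mapping cone of $\iota$ is nuclear. So by \ref{F:KP} there is an exact triangle beginning
\begin{equation}
B\xrightarrow{\ \iota\ }A\xrightarrow{\ g\ }Q,
\end{equation}
in which $Q$ is a unital Kirchberg algebra with $[1_Q]=0$. Since $g_*[1_A]=g_*\iota_*[1_B]=0$, there are unital embeddings $\rho_0,\rho_1:A\to Q$ with classes $g$ and $0$. Put
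\begin{equation}
\begin{split}
P_1&:=\{(a,f_0,f_1)\in A\oplus C([0,1],Q)^{\oplus2}\mid f_i(0)=\rho_i(a)\},\\
P_0&:=\{(a,f_0,f_1)\in P_1\mid f_0(1)=f_1(1)\}.
\end{split}
\end{equation}
The projection $P_1\to A$ is a homotopy equivalence. Its restriction to $P_0$ gives a mapping torus extension of $A$ by the suspension of $Q$, with class $\pm([\rho_0]-[\rho_1])=\pm g$. By uniqueness of cones, there are $KK$-equivalences from $B$ to $P_0$ and from $A$ to $P_1$ which intertwine $\iota$ with the inclusion map.

Let $I$ be the kernel of the surjection $P_1\to Q\oplus Q$ given by evaluation at $1$. Then $P_1^{**}=I^{**}\oplus Q^{**}\oplus Q^{**}$, and $P_0^{**}$ is the fixed point algebra for the exchange of the last two summands. By Lemmas \ref{lem:index2} and \ref{lem:delta}, $\sP$ is $\Delta$-nuclear and dilatable.

Let $\sT$ be given by Proposition \ref{prop:toeplitz}. It is $\Delta$-nuclear by cp-equivalence. It is proper because $\bE$ maps $T_0$ into $P_0$ and fixes $P_1$. So $\sT$ is sharp, and we have $KK$-equivalences $\kappa_0\in KK(B,T_0)$ and $\kappa_1\in KK(A,T_1)$ which intertwine the inclusion maps.

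Choose a nonzero projection $e\in T_0$ with $[e]=(\kappa_0)_*[1_B]$. Then also $[e]=(\kappa_1)_*[1_A]$ in $K_0(T_1)$. We check that $eT_0e\subseteq eT_1e$ is sharp. It is proper because $e$ is full in $T_0$. It is $\Delta$-nuclear by Lemma \ref{lem:index2}. Finally, if $v^*(\cdot)v$ approximates $a\mapsto\chi(eae)$, then compressing the entries of $v$ by $e$ gives an approximation of $\chi$. So it is cp-inner.

By \ref{F:KP}, the $\kappa_i$ are induced by isomorphisms $B\simeq eT_0e$ and $A\simeq eT_1e$. Transport the inclusion along them. We get an embedding $\iota'$ with sharp image and with the same $KK$-class as $\iota$. Now apply \ref{F:KP} once more.
\end{proof}

\begin{prop}\label{prop:sharpprops}
Let $\sA$ be sharp.
\begin{enumerate}
\item If $\cD$ is strongly self-absorbing, then $\sA$ is $\cD$-stable if and only if $A_0$ and $A_1$ are $\cD$-stable.
\item There is no C*-algebra strictly between $A_0$ and $A_1$, and there is no conditional expectation $A_1\to A_0$.
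\end{enumerate}
\end{prop}
\begin{proof}
(1) The inclusion $\sA\otimes\cD$ is proper, $\Delta$-nuclear and $\cO_\infty$-stable. Let $(E,F)$ be a weak Morita equivalence from $\sA$ to $\sA\otimes\cD$, as in Lemma \ref{lem:tensor}. For any self-correspondence $G$ of $\sA\otimes\cD$, cp-innerness of $\sA$ gives
\begin{equation}
G\sim F\otimes(E\otimes G\otimes F)\otimes E\prec F\otimes E\sim\id_{\sA\otimes\cD}.
\end{equation}
By Lemmas \ref{lem:delta}(1) and \ref{lem:onestep}, $\sA\otimes\cD$ is cp-inner, and hence sharp.

The first factor embedding $\cD\to\cD\otimes\cD$ is asymptotically unitarily equivalent to an isomorphism \cite{DW,Winter}. So if both $A_i$ are $\cD$-stable, both maps $A_i\to A_i\otimes\cD$ are $KK$-equivalences. Theorem \ref{thm:sharpunique} then gives $\sA\simeq\sA\otimes\cD$. The converse is clear.

(2) Let $c\in A_1\setminus A_0$. Choose states $\rho_0,\rho_1$ which agree on $A_0$ but not at $c$. For a positive contraction $x\in A_1$, the map $a\mapsto\rho_0(a)x+\rho_1(a)(1-x)$ is a c.p.\ map $\sA\to\sA$. Its value at $c$ is therefore a limit of elements $v^*cv$ with $v\in A_0$. Varying $x$, we see that $c$ generates $A_1$ as a closed $A_0$-bimodule. Both assertions follow.
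\end{proof}

Inclusions without intermediate algebras have been constructed before; see \cite{Suzuki}. The point here is that the sharp ones are classified.

\section{Examples}\label{sec:examples}

\subsection{Distinguished subalgebras of Kirchberg algebras}

\begin{example}
Let $A$ be a unital Kirchberg algebra. There is exactly one unit-preserving class in $KK(\cO_\infty,A)\simeq K_0(A)$. So $A$ contains a sharp copy of $\cO_\infty$, and any two such copies are conjugate by an automorphism of $A$. Likewise, up to isomorphism there is exactly one sharp inclusion of $\cO_2$ in $\cO_2$. It is $\cD$-stable for every strongly self-absorbing $\cD$.
\end{example}

\begin{example}
Cp-innerness cannot be dropped from Theorem \ref{res:3}. For a Rokhlin action of $\bZ_2$ on $\cO_2$, the crossed product is isomorphic to $\cO_2$ \cite{Izumi}. The inclusion $\cO_2\subseteq\cO_2\rtimes\bZ_2$ is $\Delta$-nuclear, by Lemma \ref{lem:index2} applied to the dual action. It has the same $KK$-data as the sharp inclusion of $\cO_2$ in itself. The two are not isomorphic, since only one of them admits a conditional expectation.
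\end{example}

\subsection{Non-nuclear examples}

\begin{example}
The algebras $C_r^*(\bF_n)$, $2\le n<\infty$, are cp-equivalent, because each embeds in the others as the range of a conditional expectation. They satisfy the UCT, with $K_0=\bZ$ and $K_1=\bZ^n$ \cite{Cuntz83}. Let $T_n$ be the cp-inner algebra attached to $C_r^*(\bF_n)$ by Theorem \ref{res:2}(2). The $T_n$ are simple, purely infinite, non-nuclear and pairwise non-isomorphic. Proposition \ref{prop:inner}(1) and Theorem \ref{res:1} show that the algebras $T_n\otimes\cO_2$ are all isomorphic.

Starting instead from the full algebra $C^*(\bF_\infty)$, Theorem \ref{res:2}(3) gives a family of simple non-exact C*-algebras that is classified by $K$-theory and exhausts the invariant.
\end{example}

\subsection{Questions}
All of our proofs take place after absorbing $\cO_\infty$, and we use $KK$-theory only for cp-inner inclusions. We leave two questions open.
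\begin{enumerate}
\item Are all $\cO_\infty$-stable inclusions classified by weak Morita equivalence together with a $KK$-theory built from the correspondences weakly contained in that equivalence? Proposition \ref{prop:core} holds in this generality, but we have not constructed such a theory.
\item Is there a version of Theorem \ref{res:1} for stably finite $\mathcal Z$-stable inclusions, with traces added to the invariant?
\end{enumerate}

\end{document}
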